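# An algebraic criterion for long-range order in ferromagnetic rotor systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which translation-invariant ferromagnets with circle-valued spins and finitely many types of cosine interaction are magnetized at low temperature. The interaction is encoded by a matrix of integer Laurent polynomials, and no assumption is made on the ground states. All spins are magnetized if and only if the spin-wave variance is finite and the cokernel of this matrix has codimension at least three. Under an integrability condition we also identify every order parameter, which extends the Holsztyński–Slawny criterion for Ising spins to continuous spins. As applications, we show that the Mermin–Wagner dimensions for multipole symmetries are sharp for classical rotors, and that dipoles are deconfined at weak coupling in the compact rank-two gauge theory in four dimensions.

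## 1. Introduction

### 1.1. Objectives and the problem setting

Our aim is to decide, from the interaction alone, whether a ferromagnet with continuous abelian spins orders at low temperature. Fix $d\ge2$, and put
$$\mathbb T=\mathbb R/\mathbb Z,\qquad R=\mathbb Z[x_1^{\pm1},\dots,x_d^{\pm1}].$$
For $t\in\mathbb T$, let $|t|$ be its distance to zero. We identify $R^n$ with the finitely supported integer functions on $\mathbb Z^d\times\{1,\dots,n\}$. Supports are regarded as subsets of $\mathbb Z^d$, which carries the maximum norm. A matrix over $R$ acts by convolution on real and on $\mathbb T$-valued functions. A star denotes its adjoint for the pairing $\langle f,u\rangle=\sum fu$.

A configuration $\theta$ assigns $N$ angles to each site. The interaction is an $N\times s$ matrix $P$ over $R$ with nonzero columns $P_1,\dots,P_s$. Their translates $P_e=x^yP_a$, where $e=(y,a)$, are the *bonds*. The energy is
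$$-\sum_e\cos 2\pi\langle P_e,\theta\rangle. \tag{1.1}$$
For example, $P=(x_1-1,\dots,x_d-1)$ gives the XY model. The class also contains clock anisotropies, ring exchanges, models with multipole symmetries, and compact gauge theories.

For finite $\Lambda\subset\mathbb Z^d$, let $\mu_{\Lambda,\beta}$ be the Gibbs measure at inverse temperature $\beta$ with $\theta=0$ outside $\Lambda$. Set
$$\psi_{\Lambda,\beta}(f)=\int\cos2\pi\langle f,\theta\rangle\,d\mu_{\Lambda,\beta},\qquad f\in R^N.$$
By Ginibre's inequalities [11], these numbers decrease as $\Lambda\uparrow\mathbb Z^d$ to the Fourier coefficients $\psi_\beta(f)$ of a translation-invariant state $\mu_\beta$.

We call $f$ *ordered* if $\psi_\beta(f)>0$ for some $\beta$. Otherwise $e^{2\pi i\langle f,\theta\rangle}$ has mean zero in every Gibbs state at every temperature [22]. The model is *magnetized* if the basis vectors $\delta_1,\dots,\delta_N$ of $R^N$ are all ordered. By monotonicity, giving the $s$ types of bonds different positive couplings does not change these notions.

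The symmetry group $X=\{\theta:P^*\theta=0\}$ is the Pontryagin dual of the module
$$M=R^N/PR^s.$$
Thus the symmetry is *spontaneously broken*, meaning that some $\mu_\beta$ is not $X$-invariant, exactly when some ordered $f$ is nonzero in $M$.

For spins $\pm1$, Holsztyński and Slawny [15] found a necessary and sufficient condition for symmetry breaking. For compact abelian spin groups, Pfister [24] described the translation-invariant equilibrium states in terms of the symmetries of $\mu_\beta$, wherever the free energy is differentiable. That description leaves open which symmetries are broken. To our knowledge, no general criterion for magnetization has been available for continuous spins.

### 1.2. Summary of the results

Let $\hat P(k)=P(e^{2\pi ik})$ for $k\in\mathbb T^d$. Define the dispersion matrix, its singular set and the spin-wave energy by
$$A=\hat P\hat P^*,\qquad Z=\{k:\det A(k)=0\},\qquad \mathcal E_P(f)=\inf\{\|J\|_2^2:J\in\ell^2\text{ real},\ PJ=f\}.$$
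The set $Z$ is real algebraic, and we put $\dim\emptyset=-\infty$. Plancherel's theorem gives $\sum_j\mathcal E_P(\delta_j)=\int\operatorname{tr}A^{-1}$, both sides being infinite if $\det A\equiv0$. We write $\operatorname{Ann}(f)$ for the annihilator of the class of $f$ in $M$. The height of an ideal is denoted by $\operatorname{ht}$, with $\operatorname{ht}R=\infty$.

1. **Magnetization (Theorem 6.1).** For every $P$, the model is magnetized if and only if
$$\int_{\mathbb T^d}\operatorname{tr}A(k)^{-1}\,dk<\infty\qquad\text{and}\qquad\operatorname{ht}\operatorname{Ann}M\ge3. \tag{1.2}$$

2. **Order parameters (Theorem 6.2).** If $1/\det A$ is integrable, then $f$ is ordered if and only if $\operatorname{ht}\operatorname{Ann}(f)\ge3$. Under the weaker assumption $\dim Z\le d-3$, the symmetry is spontaneously broken if and only if $M$ has an associated prime of height at least three.

3. **A Gaussian lower bound (Theorem 4.1).** If $\operatorname{Ext}^1_R(M,R)=\operatorname{Ext}^2_R(M,R)=0$, then for every $\varepsilon>0$ and all large $\beta$,
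$$\psi_\beta(f)\ge e^{-\varepsilon\mathcal E_P(f)}\qquad\text{for all }f\in R^N. \tag{1.3}$$

The first condition in (1.2) is the usual spin-wave condition. The second is arithmetic, and it cannot be read off from the size of the dispersion. For instance, the energies $-\sum\cos2\pi\Delta\theta$ and $-\sum\sum_i\cos2\pi\nabla_i^2\theta$ both have $A(k)\asymp|k|^4$. The second model is magnetized for $d\ge5$, while the first is not magnetized in any dimension.

### 1.3. Our approach

The bond variables $P^*\theta$ satisfy local linear relations modulo one. After lifting them to real numbers, the failure of these relations is an integer field of *defects*. The module $\operatorname{Ext}^2_R(M,R)$ classifies the finite clusters of defects that cannot be created locally.

When there are no such clusters, we compare the model with a Gaussian measure on a closed subgroup of Euclidean space. We retain only the defect field and one real linear measurement of the configuration. Their squared norm is bounded by a constant times the energy. A monotonicity principle then lets us replace the long-range interaction between defects by an on-site weight, and a short polymer estimate gives (1.3).

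For the converse, we estimate the probability that the defects in a cube of side $L$ have trivial total class. Long-range order makes this probability at least $e^{-\varepsilon L^{d-1}}$, with $\varepsilon\to0$ as $\beta\to\infty$. On the other hand, a prime of height two that is compatible with the spin-wave condition carries a defect of finite energy, whose classes have positive entropy per unit area. Inserting $O(L^{d-1})$ such defects at random bounds the same probability by $e^{-cL^{d-1}}$. The essential point is that $c>0$ does not depend on $\beta$.

### 1.4. Comparison with earlier work

The closest result is that of Holsztyński and Slawny [15]. They encode an Ising ferromagnet by an ideal of Laurent polynomials over $\mathbb F_2$, and decide symmetry breaking by asking whether the ideal contains the greatest common divisor of its generators. Remark 6.3 shows that our criterion takes this form when $N=1$ and $2\in PR^s$.

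Polynomial modules have since been used to describe defects of stabilizer codes by Haah [14] and, through Ext modules, by Ruba and Yang [28]. Recently, Perković and Placke [23] classified two-dimensional Ising constraint models, and Li [18] derived thermal stability of certain codes from local exactness. These works concern finite spin spaces, which have no spin waves.

For continuous spins, long-range order has been proved by reflection positivity [8], by duality and renormalization of defects [9, 12], and by a comparison with the Nishimori line [10]. Guth [13] and Fröhlich and Spencer [9] established the Coulomb phase of four-dimensional $U(1)$ gauge theory. Our lower bound follows [9, 13] in splitting defects into clusters and filling each cluster. It requires neither reflection positivity nor any geometric description of the defects.

For multipole symmetries, the critical dimensions were predicted in [29]. Absence of symmetry breaking in quantum systems was proved in [16] and, for all multipole orders, by Feistl, Schraven and Warzel [7]. We prove that classical rotors order in every dimension above their thresholds. Stability of higher-rank gauge theories was argued on physical grounds in [25, 26].

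Several tools are borrowed. The duplication arguments of Section 2 come from [11, 22, 24], and Gaussian monotonicity on lattices is due to Regev and Stephens-Davidowitz [27]. Our summable defect is modelled on the homoclinic points of Lind, Schmidt and Verbitskiy [19]. We also use the entropy formula of Lind, Schmidt and Ward [20]. Standard commutative algebra and real algebraic geometry are taken from [6] and [2].

Sections 2 and 3 collect the inequalities we need. Section 4 proves the lower bound, and Section 5 treats point defects. The criteria are assembled in Section 6 and applied in Section 7. Section 8 lists what remains open, and one algebraic estimate is left to the Appendix.

## 2. Order parameters and correlation inequalities

This section shows that the ordered observables form a module, and records the spin-wave obstruction.

A probability measure on a compact abelian group is *ferromagnetic* if its density is proportional to $\exp\sum_\chi J_\chi\operatorname{Re}\chi$, a finite sum over characters with $J_\chi\ge0$. Ginibre's inequalities [11] state that averages of characters are nonnegative and increase with the couplings. They also state that nonnegative combinations of the functions $\operatorname{Re}\chi$ are positively correlated. Letting couplings tend to infinity shows that, on a torus, averages of characters increase as the measure is restricted to smaller closed subgroups.

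Consider two ferromagnetic measures on a torus, with couplings $J\ge J'$ and Fourier coefficients $\psi,\psi'$. Write $c_f=\cos2\pi\langle f,\cdot\rangle$ and $s_f=\sin2\pi\langle f,\cdot\rangle$. The substitution $\theta=u-v$, $\theta'=u+v$ preserves Haar measure. It turns the product of the densities into a positive semidefinite kernel, since the exponent becomes
$$\sum_f\big[(J_f+J'_f)c_f(u)c_f(v)+(J_f-J'_f)s_f(u)s_f(v)\big].$$
The bilinear form $[\cdot,\cdot]$ of this kernel satisfies
$$\begin{aligned}2[c_{f+g},c_{f-g}]&=\psi(f)\psi'(g)+\psi(g)\psi'(f),\\ 2[s_{f+g},s_{f-g}]&=\psi(f)\psi'(g)-\psi(g)\psi'(f).\end{aligned}\tag{2.1}$$
The Cauchy–Schwarz inequality, with $\psi'=\psi$ in the first line, gives
$$\psi(f)^2\psi(g)^2\le\psi(f+g)\psi(f-g), \tag{2.2}$$
$$\big(\psi(f)\psi'(g)-\psi(g)\psi'(f)\big)^2\le(\psi-\psi')(f+g)\,(\psi-\psi')(f-g). \tag{2.3}$$
Both inequalities persist in infinite volume.

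### 2.1. The module of ordered observables

**Lemma 2.1.** *For each $\beta>0$, the set $\{f:\psi_\beta(f)>0\}$ is a submodule containing $PR^s$. For all large $\beta$ it is the set of ordered observables. If $f$ is ordered, then $\psi_\beta(f)\to1$ as $\beta\to\infty$.*

*Proof.* The set is a subgroup by (2.2), and it is translation invariant. Dropping all couplings except that of $P_e$ shows that it contains $P_e$. It increases with $\beta$, and it stabilizes because $R$ is Noetherian.

Suppose that $f\ne0$ and $\psi_\beta(f)>0$. For $\Lambda\supset\operatorname{supp}f$, let $w$ be the density of $\langle f,\theta\rangle$ under $\mu_{\Lambda,\beta}$. Shifting one spin on which $f$ is nonzero shows that $\log w$ has a Lipschitz constant $K$ independent of $\Lambda$. In particular $w(0)\le e^K$. The Fourier coefficients of $w$ are nonnegative, so
$$e^{-K|t|}\le\frac{w(t)}{w(0)}\le1-2e^{-K}\psi_\beta(f)(1-\cos2\pi t). \tag{2.4}$$
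Take $n$ independent copies of the system, and restrict to the subgroup on which their values of $\langle f,\theta\rangle$ agree. The common value has density proportional to $w^n$. Restricting further to the diagonal gives $\mu_{\Lambda,n\beta}$. Hence
$$\psi_{\Lambda,n\beta}(f)\ge\frac{\int\cos(2\pi t)\,w(t)^n\,dt}{\int w(t)^n\,dt}.$$
By (2.4), the right side tends to one as $n\to\infty$, uniformly in $\Lambda$. ∎

### 2.2. Free boundary conditions

Let $\nu_{\Lambda,\beta}$ be the Gibbs measure in which only the bonds supported in $\Lambda$ are kept. Its Fourier coefficients increase to those of a translation-invariant state $\nu_\beta$. We denote the limits by $\psi^0_\beta$, so that $\psi^0_\beta\le\psi_\beta$. The next fact goes back to [22, 24].

**Lemma 2.2.** *For almost every $\beta$, the field $P^*\theta$ has the same law under $\mu_\beta$ and $\nu_\beta$.*

*Proof.* On cubes, the logarithms of the two partition functions differ by $o(|\Lambda|)$. The derivative of this difference in $\beta$ is at least the sum of $(\psi_\beta-\psi_\beta^0)(P_e)$ over the bonds supported in $\Lambda$. Integrating in $\beta$, we find that $\psi_\beta(P_e)=\psi^0_\beta(P_e)$ for all $e$ and almost every $\beta$.

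For such $\beta$, suppose that $g\in PR^s$ and $\psi_\beta(g)=\psi_\beta^0(g)$. This value is positive by Lemma 2.1, so (2.3) gives the same equality at $f=g\pm P_e$. By induction it holds on all of $PR^s$. These are the Fourier coefficients of the law of $P^*\theta$. ∎

### 2.3. The spin-wave obstruction

**Lemma 2.3.** *If $f$ is ordered, then $\mathcal E_P(f)<\infty$. If $\int\operatorname{tr}A^{-1}<\infty$, then $\dim Z\le d-3$.*

*Proof.* Let $u$ be real and finitely supported, with $\|P^*u\|_2\le1$. The complex shift $\theta\mapsto\theta+iu/2\pi$ of McBryan and Spencer [21] gives
$$\psi_\beta(f)\le\exp\Big(-\langle f,u\rangle+\beta\sum_e\big(\cosh(P^*u)_e-1\big)\Big)\le e^{\beta-\langle f,u\rangle}.$$
If the left side is positive, then $P^*u\mapsto\langle f,u\rangle$ is a well-defined functional that is bounded in $\ell^2$. Its Riesz representative $J$ satisfies $PJ=f$.

The square root of the least eigenvalue of $A$ is Lipschitz and vanishes on $Z$. Thus $\operatorname{tr}A^{-1}\ge c\operatorname{dist}(k,Z)^{-2}$. If $\dim Z\ge d-2$, then $Z$ contains a smooth submanifold of codimension two, and this function is not integrable. ∎

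## 3. Two comparison inequalities

The lower bound will be obtained by weakening the interaction twice. First we replace the weight $e^{\beta\cos2\pi t}$ of each bond by the Villain weight
$$V_b(t)=\sum_{n\in\mathbb Z}e^{-\pi b(t+n)^2}.$$
Let $\psi^V_{\Lambda,b}$ denote the resulting correlations. Other relations between cosine and Villain weights are used in [1, 4].

**Lemma 3.1.** *For every $b>0$ there is $\beta_0$ such that $\psi_{\Lambda,\beta}(f)\ge\psi^V_{\Lambda,b}(f)$ for all $\beta\ge\beta_0$ and all $P$, $\Lambda$ and $f$.*

*Proof.* It suffices to show that $e^{\beta\cos2\pi(u-v)}V_b(u+v)$ is a positive semidefinite kernel on $\mathbb T$. Products of such kernels are positive semidefinite, and the second identity in (2.1), with $g=0$, then gives the claim.

Let $w(n)>0$ be the Fourier coefficients of $e^{\beta\cos2\pi t}$, normalized by $w(0)=1$. Up to a positive factor, the kernel equals
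$$\sum_{j,k}w(j+k)\,e^{-\pi(j-k)^2/b}\,e^{4\pi i(ju-kv)},$$
where $j$ and $k$ are both in $\mathbb Z$ or both in $\mathbb Z+\frac12$.

The sequence $w$ is log-concave, being proportional to the law of the difference of two independent Poisson variables. By (2.2) for a single spin, the second differences of $\log w$ are at least $2\log w(1)$. Consequently
$$1\le\frac{w(j+k)}{\sqrt{w(2j)w(2k)}}\le w(1)^{-(j-k)^2}.$$
After this diagonal normalization, each of the two coefficient matrices differs from the Toeplitz matrix $(e^{-\pi(j-k)^2/b})$ by an operator of norm at most
$$\sum_{l\in\mathbb Z}e^{-\pi l^2/b}\big(w(1)^{-l^2}-1\big).$$
This tends to zero as $\beta\to\infty$, since $w(1)\to1$. The Toeplitz matrix is bounded below by a positive constant, because its symbol is a positive multiple of $V_b$. ∎

The second comparison is a form of the monotonicity in [27]. Let $G$ be a closed subgroup of a Euclidean space and $H$ a positive definite quadratic form. We write $\langle\cdot\rangle_{G,H}$ for the average with density proportional to $e^{-H}$ with respect to Haar measure on $G$.

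**Lemma 3.2.** *Let $\Phi$ be a linear map with $\Phi(G)\subset G'$ and $H'\circ\Phi\le H$. For every continuous character $\chi$ of $G'$,*
$$\langle\chi\circ\Phi\rangle_{G,H}\ge\langle\chi\rangle_{G',H'}.$$

*Proof.* Suppose first that $G=G'$ is a lattice and $\Phi$ is the identity. Write $\chi(x)=e^{it\cdot x}$. Pairs in $G^2$ are uniquely of the form $(u-v,u+v)$, with $u,v$ in the same coset of $G$ in $\frac12G$. The difference of the two averages is a positive multiple of
$$\sum_{u,v}\sin(t\cdot u)\sin(t\cdot v)\,e^{-(H+H')(u)-(H+H')(v)}\,e^{2(H-H')(u,v)}.$$
The last factor is a positive semidefinite kernel, so the sum is nonnegative. Riemann sums extend this monotonicity in $H$ to every closed subgroup.

In general, consider on $G\times G'$ the form
$$\epsilon H(x)+(1-\epsilon)H'(y)+\lambda\|y-\Phi x\|^2 .$$
The average of $\chi(y)$ increases with $\lambda$. At $\lambda=0$ it is $\langle\chi\rangle_{G',(1-\epsilon)H'}$. As $\lambda\to\infty$ it tends to the average of $\chi\circ\Phi$ on $G$ for the form $\epsilon H+(1-\epsilon)H'\circ\Phi\le H$. Apply monotonicity once more and let $\epsilon\to0$. ∎

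## 4. A Gaussian lower bound: the case without point defects

We prove (1.3) in a form that also applies to submodules of $M$. The bound (1.3) itself is the case in which $P'=P$ and $F,S$ are identity matrices.

**Theorem 4.1.** *Let $P'$ be an $N'\times s'$ matrix over $R$ whose cokernel $M'$ satisfies*
$$\operatorname{Ext}^1_R(M',R)=\operatorname{Ext}^2_R(M',R)=0. \tag{4.1}$$
*Let $F$ and $S$ be matrices over $R$ with $FP'=PS$. For every $\varepsilon>0$ there is $\beta_0$ such that*
$$\psi_\beta(Ff)\ge e^{-\varepsilon\mathcal E_{P'}(f)}\qquad\text{for all }\beta\ge\beta_0,\ f\in R^{N'}.$$

Since $R$ is Cohen–Macaulay, (4.1) holds whenever $\operatorname{ht}\operatorname{Ann}M'\ge3$; see [6, Chapter 18].

### 4.1. Reduction to a gas of defects

Extend $P'$ to a free resolution of $M'$ and take adjoints. Up to the involution $x\mapsto x^{-1}$, this is the complex that computes Ext. Hence (4.1) says that
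$$R^{N'}\xrightarrow{P'^*}R^{s'}\xrightarrow{C}R^{t}\xrightarrow{C_1}R^{t_1}$$
is exact at the two middle terms. For finite $W\subset\mathbb Z^d$, let $\mathcal N_W$ be the lattice of elements of $\operatorname{im}C=\ker C_1$ supported in $W$.

Let $J\in\ell^2$ be real with $P'J=f\in R^{N'}$. Define
$$\chi(q)=e^{-2\pi i\langle J,m\rangle}\qquad\text{for }q=Cm,\ m\in R^{s'}.$$
This is a well-defined character. Indeed, $Cm=0$ implies $m=P'^*v$ with $v\in R^{N'}$, and then $\langle J,m\rangle=\langle f,v\rangle\in\mathbb Z$.

**Lemma 4.2.** *For large $\kappa$,*
$$\langle\chi\rangle_{\mathcal N_W,\,\kappa\|\cdot\|_2^2}\ge e^{-\varepsilon(\kappa)\|J\|_2^2},$$
*where $\varepsilon(\kappa)$ is independent of $W$ and $J$ and tends to zero as $\kappa\to\infty$.*

*Proof of Theorem 4.1.* We may assume that $f\neq0$ and $\mathcal E_{P'}(f)<\infty$. Choose $J$ as above. In the Villain model on $\Lambda$, lift $\theta$ to a real field $u$ supported in $\Lambda$. Let $n$ collect the summation indices in $V_b$ for the bonds that meet $\Lambda$. The field $\xi=P^*u+n$ ranges over a closed subgroup $G$ of a Euclidean space, and its law is Gaussian on $G$ with $H(\xi)=\pi b\|\xi\|_2^2$.

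Since $S^*\xi=P'^*F^*u+S^*n$, we have
$$\langle J,S^*\xi\rangle=\langle Ff,u\rangle+\langle J,S^*n\rangle,\qquad CS^*\xi=CS^*n.$$
Thus $\Phi\xi=(\langle J,S^*\xi\rangle,\,CS^*\xi)$ maps $G$ into $G'=\mathbb R\times\mathcal N_W$ for a large $W$. The character $(\tau,q)\mapsto e^{2\pi i\tau}\chi(q)$ pulls back to $e^{2\pi i\langle Ff,\theta\rangle}$. Put
$$H'(\tau,q)=\kappa\big(\tau^2/\|J\|_2^2+\|q\|_2^2\big).$$
Then $H'\circ\Phi\le H$ as soon as $\pi b\ge\kappa\|S\|^2(1+\|C\|^2)$, with operator norms on $\ell^2$.

Choose $\kappa$, then $b$, and then $\beta_0$ from Lemma 3.1. For $\beta\ge\beta_0$, Lemmas 3.1, 3.2 and 4.2 give
$$\psi_{\Lambda,\beta}(Ff)\ge\exp\big(-(\pi^2/\kappa+\varepsilon(\kappa))\|J\|_2^2\big).$$
None of these choices depends on $\Lambda$ or $J$. Taking $\kappa$ large, letting $\Lambda\uparrow\mathbb Z^d$ and minimizing over $J$ proves the theorem. ∎

### 4.2. The polymer estimate

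We need to fill a cluster of defects at a cost at most exponential in its size. The following bound is proved in the Appendix.

**Lemma 4.3.** *For every matrix $C$ over $R$ there is $K$ with the following property. If $q\in\operatorname{im}C$ has support of diameter at most $\ell$, then $q=Cm$ for some $m$ over $R$ with $\|m\|_1\le K^{\ell+1}\|q\|_1$.*

*Proof of Lemma 4.2.* Choose $r$ so that functions whose supports are more than $r$ apart have disjointly supported images under $C_1$. A *polymer* is a nonzero $q\in\ker C_1$ whose support is connected by steps of length at most $r$. Every element of $\mathcal N_W$ is uniquely a sum of polymers at mutual distances greater than $r$.

Let $\bar q$ be the $r$-neighborhood of $\operatorname{supp}q$. There is $K$ such that $|\bar q|\le K\|q\|_1$, and such that at most $K^n$ polymers with $\|q\|_1=n$ contain a given site.

For real activities with $|\zeta(q)|\le e^{-\kappa\|q\|_1}$, let $\Xi_W(\zeta)$ be the sum of $\prod\zeta(q)$ over the families of separated polymers in $W$. For $y\in W$,
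$$\Xi_W=\Xi_{W\setminus y}+\sum_{q:\ y\in\operatorname{supp}q\subset W}\zeta(q)\,\Xi_{W\setminus\bar q}.$$
Take $\kappa$ so large that $\sum_{n\ge1}(K2^Ke^{-\kappa})^n\le\frac12$. Induction on $|W|$ then gives $\frac12\le\Xi_W/\Xi_{W\setminus y}\le\frac32$. Hence, for every polymer in $W$,
$$0<\frac{\partial\log\Xi_W}{\partial\zeta(q)}=\frac{\Xi_{W\setminus\bar q}}{\Xi_W}\le2^{K\|q\|_1}.$$

Put $\zeta_0(q)=e^{-\kappa\|q\|_2^2}$ and $\zeta_1=\zeta_0\operatorname{Re}\chi$. Since $q$ and $-q$ have the same support, the average in the lemma equals $\Xi_W(\zeta_1)/\Xi_W(\zeta_0)$. Interpolating linearly between the two activities, we see that its logarithm is at least
$$-\sum_q(2^Ke^{-\kappa})^{\|q\|_1}\big(1-\operatorname{Re}\chi(q)\big).$$
For $q=Cm$, Young's inequality bounds the sum over the translates of $q$:
$$\sum_y\big(1-\operatorname{Re}\chi(x^yq)\big)\le2\pi^2\sum_y\langle J,x^ym\rangle^2\le2\pi^2\|m\|_1^2\|J\|_2^2 .$$
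A polymer has diameter at most $r\|q\|_1$, so Lemma 4.3 provides $m$ with $\|m\|_1\le K_1^{\|q\|_1}$. We may therefore take
$$\varepsilon(\kappa)=2\pi^2\sum_{n\ge1}(KK_1^22^Ke^{-\kappa})^n. \qquad ∎$$

## 5. Absence of order: the case with point defects

We now turn to the arithmetic obstruction. For a prime $\mathfrak p\subset R$, let $Z(\mathfrak p)\subset\mathbb T^d$ be the common zero set of its elements. Let $B_L=[-L,L]^d\cap\mathbb Z^d$, and let $\operatorname{ct}$ denote the constant term.

**Theorem 5.1.** *Let $\mathfrak p$ be a prime of height two with $\dim Z(\mathfrak p)\le d-3$. Then no $f$ with $\operatorname{Ann}(f)\subset\mathfrak p$ is ordered.*

The proof uses two lemmas about such a prime, which are proved in Section 5.2. The first constructs a summable defect.

**Lemma 5.2.** *Suppose that a power of $\mathfrak p$ annihilates $M$, and that $g\in R^N$ has $\operatorname{Ann}(g)=\mathfrak p$. Let $Q$ be a row of $t$ generators of $\mathfrak p$, and choose $S$ with $PS=gQ$. There are an $R$-linear map $\omega:\ker P\to R$ and a real function $\eta$ on the bonds such that:*

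1. *$|\eta(y,a)|\le K(1+|y|)^{-d-1}$;*
2. *$\langle J,\eta\rangle=\operatorname{ct}\omega(J)$ for all $J\in\ker P\subset R^s$;*
3. *if $c\in R$ and $c\,\omega\circ S:\ker Q\to R$ extends $R$-linearly to $R^t$, then $c\in\mathfrak p$.*

The second expresses the surface entropy of the defect classes. Let $X_{\mathfrak p}\subset\mathbb T^{\mathbb Z^d}$ be the dual group of $R/\mathfrak p$, with Haar probability measure $d\gamma$.

**Lemma 5.3.** *There are $r,c_0>0$, depending only on $\mathfrak p$, such that for large $L$ the set*
$$\Big\{\gamma\in X_{\mathfrak p}:\sum_{y\in B_L}|\gamma_y|^2\le r|B_L|\Big\}$$
*has measure at most $e^{-c_0L^{d-1}}$.*

### 5.1. Proof of Theorem 5.1

Suppose that $f$ is ordered and $\operatorname{Ann}(f)\subset\mathfrak p$. Then $f\ne0$ in $M_{\mathfrak p}$. By Krull's intersection theorem, $f\notin\mathfrak p^mM_{\mathfrak p}$ for some $m$. Append generators of $\mathfrak p^mR^N$ to the columns of $P$. This increases all correlations and replaces $M$ by $M/\mathfrak p^mM$.

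Now $\mathfrak p$ is a minimal prime of the module $Rf\subset M$, so some multiple $g$ of $f$ has annihilator exactly $\mathfrak p$. By Lemma 2.1, $g$ is ordered. We are thus in the setting of Lemma 5.2.

Choose $\ell\ge1$ such that the entries of $Q$, and a finite set of generators of $\ker Q$, are supported in $B_\ell$. Put
$$\Sigma_L=B_{2L+2\ell}\setminus B_{2L-2\ell},\qquad \epsilon_0=\big(8\max_b\|Q_b\|_1\big)^{-1}.$$
Let $\Omega_L$ be the set of $\mathbb T$-valued bond fields $\xi$ for which there is $\varphi\in\mathbb T^{\mathbb Z^d}$ with
$$Q^*\varphi=S^*\xi\ \text{ on }B_{3L},\qquad|\varphi|<\epsilon_0\ \text{ on }\Sigma_L. \tag{5.1}$$
We regard $\Omega_L$ as an event for $\xi=P^*\theta$. It depends on finitely many bonds. Since $S^*P^*\theta=Q^*g^*\theta$, it says that $g^*\theta$ lies in the sum of an open set and a subgroup. It is therefore open in $\theta$.

**Step 1: a lower bound on the probability.** The event holds if $|g^*\theta|<\epsilon_0$ on $\Sigma_L$. The function $\phi(t)=\max(0,1-|t|/\epsilon_0)$ has nonnegative summable Fourier coefficients. Ginibre's inequality gives
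$$\mu_\beta(\Omega_L)\ge\Big(\int\phi(\langle g,\theta\rangle)\,d\mu_\beta\Big)^{|\Sigma_L|}.$$
By Lemma 2.1, the integral tends to one as $\beta\to\infty$. Since $|\Sigma_L|=O(L^{d-1})$, we can fix a $\beta$ for which Lemma 2.2 applies and
$$\nu_\beta(\Omega_L)=\mu_\beta(\Omega_L)\ge e^{-c_0L^{d-1}/2}\qquad\text{for all large }L. \tag{5.2}$$
From now on, constants other than $r$ and $c_0$ may depend on $\beta$.

**Step 2: the event determines the class of inserted defects.** Let $n=O(L^{d-1})$ and $y_1,\dots,y_n\in B_L$. For $b\in\{0,1\}^n$, put
$$c_b=\sum_ib_ix^{y_i},\qquad\eta_i=(x^{y_i})^*\eta,\qquad\eta_b=c_b^*\eta=\sum_ib_i\eta_i.$$
We claim that, for large $L$,
$$\xi+\eta_b\in\Omega_L\ \text{ and }\ \xi+\eta_{b'}\in\Omega_L\quad\Longrightarrow\quad c_b-c_{b'}\in\mathfrak p. \tag{5.3}$$

Let $c=c_b-c_{b'}$. Subtract the two fields given by (5.1), and lift the difference to a real field $\varphi$ with $|\varphi|<2\epsilon_0$ on $\Sigma_L$. Then
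$$\zeta=S^*c^*\eta-Q^*\varphi$$
is integer-valued on $B_{3L}$. On $B_{2L+\ell}\setminus B_{2L-\ell}$ it is bounded by $O(nL^{-d-1})+\frac14<1$, so it vanishes there. Let $\zeta_0=\zeta1_{B_{2L}}\in R^t$.

Let $J$ be the translate by $z$ of one of the chosen generators of $\ker Q$. If $|z|\le2L$, then $\zeta_0=\zeta$ on the support of $J$. Since $QJ=0$, this gives
$$\langle J,\zeta_0\rangle=\langle cSJ,\eta\rangle=\operatorname{ct}\big(c\,\omega(SJ)\big). \tag{5.4}$$
If $|z|>2L$, then $\zeta_0$ vanishes on the support of $J$. The right side of (5.4) also vanishes, because $c$ is supported in $B_L$ and $\omega(SJ)$ is supported within a bounded distance of $z$.

Hence (5.4) holds on all of $\ker Q$. Applying it to all translates shows that $c\,\omega\circ S$ is the restriction of the $R$-linear map $\zeta_0^*:R^t\to R$. Part 3 of Lemma 5.2 gives (5.3).

**Step 3: an upper bound in finite volume.** Let $\Lambda$ be so large that the bonds on which $\Omega_L$ depends are supported in $\Lambda$. Under $\nu_{\Lambda,\beta}$, the variables $\xi_e$ of the bonds supported in $\Lambda$ range over a compact group $Y$. Their density is proportional to $e^{U}$, where $U(\xi)=\beta\sum_e\cos2\pi\xi_e$.

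The annihilator of $Y$ is contained in $\ker P$. By part 2 of Lemma 5.2, each $\eta_i$, restricted to these bonds and reduced modulo one, belongs to $Y$. Invariance of Haar measure under the shifts $\eta_b$ yields
$$\nu_{\Lambda,\beta}(\Omega_L)\le\sup_{\xi\in Y}\frac{\sum_be^{U(\xi+\eta_b)}1_{\Omega_L}(\xi+\eta_b)}{\sum_be^{U(\xi+\eta_b)}}. \tag{5.5}$$

Fix $\xi$ and set $h_i=U(\xi+\eta_i)-U(\xi)$, so that $|h_i|\le2\pi\beta\|\eta\|_1$. Adding the defects one at a time and bounding the second derivative of the cosine, we get
$$\Big|U(\xi+\eta_b)-U(\xi)-\sum_ib_ih_i\Big|\le\mathcal I:=4\pi^2\beta\sum_{i<j}\langle|\eta_i|,|\eta_j|\rangle .$$
By (5.3), the ratio in (5.5) is therefore at most $e^{2\mathcal I}$ times the probability that $c_b$ lies in one given coset of $\mathfrak p$. Here the $b_i$ are independent, with means $\lambda_i=e^{h_i}/(1+e^{h_i})$.

Fourier inversion on $R/\mathfrak p$ bounds this probability by
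$$\int_{X_{\mathfrak p}}\prod_i\big|1-\lambda_i+\lambda_ie^{2\pi i\gamma_{y_i}}\big|\,d\gamma\le\Pi:=\int_{X_{\mathfrak p}}\prod_i\big(1-a|\gamma_{y_i}|^2\big)\,d\gamma .$$
The constant $a\in(0,1]$ depends only on $\beta\|\eta\|_1$. We conclude that $\nu_{\Lambda,\beta}(\Omega_L)\le e^{2\mathcal I}\Pi$. This bound does not involve $\Lambda$. As $\Omega_L$ is open, it also holds for $\nu_\beta$.

**Step 4: the choice of positions.** Take $n=\lceil c_0L^{d-1}/(ar)\rceil$, and choose the $y_i$ independently and uniformly in $B_L$. Then
$$\mathbb E\,\mathcal I\le4\pi^2\beta n^2\|\eta\|_1^2/|B_L|=O(L^{d-2}).$$
By Lemma 5.3,
$$\mathbb E\,\Pi=\int\Big(1-\frac a{|B_L|}\sum_{y\in B_L}|\gamma_y|^2\Big)^nd\gamma\le e^{-c_0L^{d-1}}+e^{-arn}\le2e^{-c_0L^{d-1}}.$$
By Markov's inequality, some choice of positions makes both $\mathcal I$ and $\Pi$ at most three times their means. Hence
$$\nu_\beta(\Omega_L)\le6\exp\big(-c_0L^{d-1}+O(L^{d-2})\big),$$
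which contradicts (5.2). ∎

### 5.2. Proofs of the lemmas

Since $\mathfrak p$ has height two, after permuting the coordinates we are in one of two cases.

- **(a)** $\mathfrak p$ contains a rational prime $p$, and $x_1,\dots,x_{d-1}$ are a transcendence basis of $R/\mathfrak p$ over $\mathbb F_p$.
- **(b)** $\mathfrak p\cap\mathbb Z=0$, and $x_1,\dots,x_{d-2}$ are a transcendence basis of $R/\mathfrak p$ over $\mathbb Q$.

*Proof of Lemma 5.2.* We first find $\rho_0\in R\setminus\mathfrak p$ that vanishes on $Z(\mathfrak p)$. If $Z(\mathfrak p)$ is empty, take $\rho_0=1$. Otherwise we are in case (b) and $d\ge3$.

The projection of $Z(\mathfrak p)$ to the first $d-2$ circles has empty interior. By quantifier elimination, it is a finite union of sets defined by rational polynomial equations and strict inequalities in the cosines and sines. Each nonempty one of these sets satisfies an equation that is nontrivial on $\mathbb T^{d-2}$. Multiply these equations, take the norm from $\mathbb Q(i)$ to $\mathbb Q$, and clear denominators. This gives a nonzero integer Laurent polynomial $\rho_0$ in $x_1,\dots,x_{d-2}$. It is not in $\mathfrak p$, by algebraic independence.

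Let $G_1,\dots,G_v$ generate a power of $\mathfrak p$ that annihilates $M$, and put $\Gamma=\sum_iG_i^*G_i$. The zero set of $\hat\Gamma\ge0$ is $Z(\mathfrak p)$. The Łojasiewicz inequality [2, §2.6] gives $|\hat\rho_0|^j\le K\hat\Gamma$ for some $j$.

Let $\rho=\rho_0^{m}$ with $m\ge j(d+2)+d+1$. For $0<\epsilon\le1$, the derivatives of $\hat\rho/(\hat\Gamma+\epsilon)$ of order at most $d+1$ are bounded by a constant times
$$|\hat\rho_0|^{m-d-1}(\hat\Gamma+\epsilon)^{-d-2},$$
which is bounded uniformly in $\epsilon$. Letting $\epsilon\to0$, we obtain a real sequence $u$ with
$$|u(y)|\le K(1+|y|)^{-d-1},\qquad u\Gamma=\rho$$
in the convolution algebra $\ell^1(\mathbb Z^d)$.

Next, $\operatorname{Ext}^2_R(M,R)$ is the quotient of $\operatorname{Hom}_R(\ker P,R)$ by the maps that extend to $R^s$. The same description holds for $R/\mathfrak p$ and $Q$. The inclusion $R/\mathfrak p\to M$, $1\mapsto g$, induces the map
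$$\operatorname{Ext}^2_R(M,R)\longrightarrow\operatorname{Ext}^2_R(R/\mathfrak p,R),\qquad\omega_0\longmapsto\omega_0\circ S .$$
The ring $R_{\mathfrak p}$ is regular local of dimension two. After localizing at $\mathfrak p$, this map is onto because $\operatorname{Ext}^3$ vanishes, and its target is the residue field. Choose $\omega_0$ whose image there is nonzero, and put $\omega=\rho\omega_0$. Since $\rho\notin\mathfrak p$, part 3 holds.

Finally, $G_i$ annihilates $\operatorname{Ext}^2_R(M,R)$, so $G_i\omega_0$ extends to an $R$-linear map $m_i:R^s\to R$. Define $\eta$ by
$$\langle J,\eta\rangle=\operatorname{ct}\Big(u\sum_iG_i^*m_i(J)\Big),\qquad J\in R^s.$$
Part 1 follows from the decay of $u$. Part 2 follows from $u\Gamma=\rho$. ∎

For the second lemma we use two published results. Let $g$ be a nonzero element of an integer Laurent polynomial ring $R'$.

- The shift action on the dual of $R'/(g)$ has topological entropy $\int\log|\hat g|$ [20].
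- This integral is positive unless $g$ is a unit times a product of polynomials $\Phi_n(x^v)$, with $\Phi_n$ cyclotomic and $v\ne0$ [3].

*Proof of Lemma 5.3.* We claim that there is a subring $R'$, generated by $d-1$ of the variables and their inverses, such that $\mathfrak p\cap R'=(g)$ with $\int\log|\hat g|>0$. In case (a), take the first $d-1$ variables and $g=p$.

In case (b), consider the variables $x_1,\dots,x_{d-2},x_j$, for $j=d-1$ and for $j=d$. For each choice, $\mathfrak p\cap R'$ is a prime of height one, and hence principal. Suppose that both integrals vanish. Then $\mathfrak p$ contains $x^{v}-1$ and $x^{v'}-1$, where algebraic independence forces
$$v_{d-1}\ne0=v_d,\qquad v'_d\ne0=v'_{d-1}.$$
The complex variety of $\mathfrak p$ has dimension $d-2$ and lies in the algebraic group $\{x^v=x^{v'}=1\}$, which has the same dimension. It therefore contains a component of this group, that is, a torsion translate of a subtorus. This gives $\dim Z(\mathfrak p)\ge d-2$, a contradiction. The claim follows.

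Let $X'$ be the dual of $R'/(g)$. Positive entropy provides $h>0$ and $\epsilon\in(0,\frac12)$ with the following property. For every large cube $D\subset\mathbb Z^{d-1}$, there is a set of at least $e^{h|D|}$ points of $X'$, any two of which differ by at least $\epsilon$ at some site of $D$.

Consider an $\ell^2(D)$-ball of radius $2\sqrt{r|D|}$. A point of this ball differs from the center by at least $\epsilon/2$ at no more than $16r|D|/\epsilon^2$ sites. Partition $\mathbb T$ into at most $2/\epsilon$ arcs of length less than $\epsilon$. Within our separated set, a point of the ball is determined by these sites and the arcs that contain its values there. So the ball contains at most
$$\sum_{j\le16r|D|/\epsilon^2}\binom{|D|}j(2/\epsilon)^j\le e^{h|D|/2}$$
points of the set, provided that $r$ is small.

A greedy selection now gives at least $e^{h|D|/2}$ disjoint balls of radius $\sqrt{r|D|}$ with centers in $X'$. They have equal Haar measure, which is thus at most $e^{-h|D|/2}$.

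Since $R'/(g)$ embeds in $R/\mathfrak p$, the restriction of $\gamma$ to any translate of the chosen hyperplane is Haar distributed on $X'$. If the mean of $|\gamma_y|^2$ over $B_L$ is at most $r$, the same is true on one of the $2L+1$ parallel slices. A union bound completes the proof. ∎

## 6. The criterion for long-range order

We can now combine the two bounds. First we note that
$$\dim Z\le d-3\ \text{ and }\ f\text{ ordered}\quad\Longrightarrow\quad\operatorname{ht}\operatorname{Ann}(f)\ge3. \tag{6.1}$$
Indeed, $R$ is catenary and its maximal ideals have height $d+1\ge3$. An annihilator of height at most two therefore lies in a prime $\mathfrak p$ of height exactly two. The $N\times N$ minors of $P$ annihilate $M$, so they belong to $\mathfrak p$. By the Cauchy–Binet formula, $\det A$ is the sum of their squared moduli. Thus $Z(\mathfrak p)\subset Z$, and Theorem 5.1 applies.

**Theorem 6.1.** *The model (1.1) is magnetized if and only if $\int\operatorname{tr}A^{-1}<\infty$ and $\operatorname{ht}\operatorname{Ann}M\ge3$. In that case, for all large $\beta$, the translates of $\mu_\beta$ by the elements of $X$ are pairwise distinct.*

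*Proof.* Under the two conditions, (4.1) holds for $M$ and every $\mathcal E_P(\delta_j)$ is finite. Theorem 4.1 shows that the model is magnetized. By Lemma 2.1, $\psi_\beta>0$ on all of $R^N$ for large $\beta$. Translation by $\gamma$ multiplies the Fourier coefficient at $f$ by $e^{2\pi i\langle f,\gamma\rangle}$, so the translates are distinct.

Conversely, suppose that the model is magnetized. Lemma 2.3 gives $\int\operatorname{tr}A^{-1}<\infty$ and $\dim Z\le d-3$. By (6.1), each $\operatorname{Ann}(\delta_j)$ has height at least three. So does their intersection, which is $\operatorname{Ann}M$. ∎

**Theorem 6.2.**

1. *If $1/\det A$ is integrable, then $f$ is ordered if and only if $\operatorname{ht}\operatorname{Ann}(f)\ge3$.*
2. *If $\dim Z\le d-3$, then the symmetry is spontaneously broken if and only if $M$ has an associated prime of height at least three.*

*Proof.* We have $\operatorname{tr}A^{-1}\le K/\det A$, so $\dim Z\le d-3$ in both parts. Necessity follows from (6.1). For part 2, take an associated prime of $Rf\subset M$, where $f$ is ordered and nonzero in $M$.

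For sufficiency, suppose that $\operatorname{ht}\operatorname{Ann}(f)\ge3$, and let $Q$ be a row of generators of $\operatorname{Ann}(f)$. Apply Theorem 4.1 with $P'=Q$ and $F=f$. It shows that, for $\tau\in R$, the observable $\tau f$ is ordered whenever
$$\mathcal E_Q(\tau)=\int_{\mathbb T^d}\frac{|\hat\tau|^2}{\sum_b|\hat Q_b|^2}<\infty. \tag{6.2}$$
The $N\times N$ minors of $P$ lie in $\operatorname{Ann}(f)$, so $\det A\le K\sum_b|\hat Q_b|^2$. In part 1 we may therefore take $\tau=1$.

In part 2, choose $f$ so that $\mathfrak q=\operatorname{Ann}(f)$ is a prime of height at least three. We need $\tau\notin\mathfrak q$ satisfying (6.2). If $\mathfrak q$ contains a nonzero integer, then $\hat Q$ never vanishes and $\tau=1$ works.

Otherwise, the Jacobian criterion [6, §16.6] gives a $3\times3$ minor $\tau$ of $(x_j\partial_jQ_b)$ that is not in $\mathfrak q$. Relabel so that it involves $Q_1,Q_2,Q_3$ and $x_1,x_2,x_3$. Then $\hat\tau$ is a linear combination of the Jacobians, in $k_1,k_2,k_3$, of the eight real maps $v=(v_1,v_2,v_3)$ with $v_b\in\{\operatorname{Re}\hat Q_b,\operatorname{Im}\hat Q_b\}$.

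By Bézout's theorem, the number of nondegenerate preimages of a point under $v$ is bounded, uniformly in the remaining coordinates of $k$. The area formula gives
$$\int_{\mathbb T^3}\frac{|\operatorname{Jac}v|}{|v|^2}\le K\int_{z\in\mathbb R^3,\ |z|\le K}\frac{dz}{|z|^2}<\infty .$$
Since $|v|^2\le\sum_b|\hat Q_b|^2$ and $\hat\tau$ is bounded, (6.2) follows. ∎

**Remark 6.3.** Let $N=1$ and $2\in PR^s$, so that the ground states take only the values $0$ and $\frac12$. Then $Z$ is empty. Let $G$ be the greatest common divisor of the $P_a$ modulo two, assuming that they are not all zero. By unique factorization, $\operatorname{ht}\operatorname{Ann}(f)\ge3$ if and only if $G$ divides $f$ modulo two. The symmetry is therefore broken exactly when $G$ is not in the ideal generated by the $P_a$ modulo two. This is the condition found in [15] for Ising spins.

## 7. Examples

We apply the results to three families: models with multipole symmetries, models for which spin-wave theory is misleading, and gauge theories.

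### 7.1. Multipole symmetries

Let $N=1$ and $m\ge1$, and take as bonds all differences $\nabla^\alpha\theta$ with $|\alpha|=m$. The energy is invariant under adding to $\theta$ any polynomial of degree less than $m$. The case $m=2$ is the dipole-conserving XY model.

**Corollary 7.1.** *For $|\alpha|<m$, the observable $\nabla^\alpha\theta$ is ordered if and only if $d>2(m-|\alpha|)$. In particular, the model is magnetized if and only if $d>2m$.*

*Proof.* Here $A(k)\asymp|k|^{2m}$, so the stated inequality is equivalent to finiteness of the spin-wave energy. It is necessary by Lemma 2.3. It also implies $d\ge3$. The ideal $(x_1-1,\dots,x_d-1)^m$ has height $d$, so Theorem 4.1 gives sufficiency. ∎

Order of $\nabla^\alpha\theta$ breaks the symmetry $\theta_y\mapsto\theta_y+ty^\alpha$. The range in Corollary 7.1 is exactly the complement of the range in which [7] excludes such breaking for quantum systems.

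### 7.2. The effect of the arithmetic condition

Let $N=1$ and $M\ne0$. By Krull's height theorem, magnetization requires at least three types of bonds. This proves the assertion about $\cos2\pi\Delta\theta$ in Section 1.2. The bonds $(x_i-1)^2$, on the other hand, generate an ideal of height $d$.

Even a gap in the dispersion does not suffice. The planar model $P=(x_1-2,\,x_2-3)$ has $A\ge5$ and is never magnetized. The three-dimensional model $P=(x_1-2,\,x_2-3,\,x_3-5)$ is magnetized.

Next let $P=(x_d-1,P_1,\dots,P_s)$, where the $P_a$ do not involve $x_d$. This is a quantum rotor model with ring exchanges $P_a$, in discrete imaginary time. After integrating over $k_d$, Theorem 6.1 says that it is magnetized if and only if the $P_a$ have no common nonunit factor and
$$\int_{\mathbb T^{d-1}}\Big(\sum_a|\hat P_a|^2\Big)^{-1/2}<\infty .$$
When the $P_a$ are all the second differences, condensation occurs exactly in three or more space dimensions, in agreement with the prediction of [17].

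### 7.3. Higher-rank gauge theories

Let $G=(G_1,\dots,G_N)$ be a row over $R$, and let the columns of $P$ generate $\ker G$. Then (1.1) has the gauge symmetry $\theta\mapsto\theta+G^*\alpha$.

**Corollary 7.2.** *If the ideal $\mathfrak g=(G_1,\dots,G_N)$ has height at least four, then (1.3) holds.*

*Proof.* We have $M\cong\mathfrak g$, and $\operatorname{Ext}^i_R(\mathfrak g,R)=\operatorname{Ext}^{i+1}_R(R/\mathfrak g,R)=0$ for $i=1,2$. ∎

For $G_i=x_i-1$ this is the known bound of [9, 13]. The scalar charge theory of [25, 26] corresponds to $d=4$ and
$$G_0=x_4-1,\qquad G_{ij}=(x_i-1)(x_j-1),\quad1\le i\le j\le3 .$$
Write $\delta_0$ and $\delta_{ij}=\delta_{ji}$ for the basis vectors. The electric and magnetic bonds are
$$P_{ij}=G_{ij}\delta_0-G_0\delta_{ij},\qquad (x_i-1)\delta_{jl}-(x_j-1)\delta_{il}.$$
The magnetic bonds generate the relations among the quadratic monomials $G_{ij}$, and $G_0$ is not a zero divisor modulo these monomials. So the bonds generate $\ker G$. The ideal $\mathfrak g$ has height four, and Corollary 7.2 applies.

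Consider static charges $\sigma=\sum a_{ij}G_{ij}$, where the $a_{ij}\in R$ do not involve $x_4$. Their Wilson observable over a time $T$ is
$$f_T=(1+x_4+\dots+x_4^{T-1})\sum a_{ij}P_{ij}.$$
Let $a'$ be any finitely supported real field on $\mathbb Z^3$ with the same $\sigma$. Then $\sum(a-a')_{ij}\delta_{ij}$ is a real combination of magnetic bonds, which gives $\mathcal E_P(f_T)\le T\|a'\|_2^2+O(1)$. The relations among the $G_{ij}$ span the kernel of $(\hat G_{ij}(k))$ for $k\ne0$, so finitely supported fields $a'$ approach the $\ell^2$ minimum. Therefore, at weak coupling,
$$\limsup_{T\to\infty}\Big(-\frac1T\log\psi_\beta(f_T)\Big)\le\varepsilon\int_{\mathbb T^3}\frac{|\hat\sigma|^2}{\sum|\hat G_{ij}|^2}.$$
For two opposite dipoles, $\sigma=(x_1-1)(1-x^y)$, the integral is bounded uniformly in their separation $y$. Thus dipoles are deconfined.

## 8. Concluding remarks

We have shown that only two things can prevent a ferromagnet of the form (1.1) from being magnetized at low temperature: a divergent spin-wave variance, and a component of codimension at most two in the support of $M$. The same ideas identify all order parameters when $1/\det A$ is integrable.

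Three questions remain. First, Theorem 6.1 has no hypothesis on $P$, but our description of partial order is incomplete outside the assumptions of Theorem 6.2. When $\dim Z\ge d-2$, defects of logarithmic energy can occur, as in the theory of two-dimensional melting, and a multiscale argument seems necessary. Second, Lemma 3.1 does not give the expected rate $\varepsilon=O(1/\beta)$ in (1.3). Sharp asymptotics, such as those of [5] for the Villain model, would require a finer analysis. Third, it would be useful to extend the condensation criterion of Section 7.2 to continuous time.

## Appendix A. Proof of Lemma 4.3

We use division by a strong Gröbner basis over $\mathbb Z$, measured in a weighted norm. Let $\mathcal N=\operatorname{im}C\cap\mathbb Z[x_1,\dots,x_d]^t$, and order the monomials $x^\alpha\delta_j$ lexicographically in $(\alpha,j)$.

There are $g_1,\dots,g_r\in\mathcal N$ such that the leading term of every nonzero element of $\mathcal N$, including its coefficient, is a multiple of the leading term of one $g_i$. To see this, let $c_\mu\mathbb Z$ be the ideal of leading coefficients at the monomial $\mu$. By Noetherianity, finitely many terms $c_{\mu_i}\mu_i$ generate the module of leading terms. Hence $c_\mu$ is the greatest common divisor of the $c_{\mu_i}$ with $\mu_i\mid\mu$. If $\mu'$ is the least common multiple of these $\mu_i$, then $\mu'\mid\mu$ and $c_{\mu'}\mid c_\mu$. It thus suffices to take one element with leading term $c_{\mu'}\mu'$ for each of the finitely many possible $\mu'$.

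Give $x^\alpha\delta_j$ the weight $w\cdot\alpha+j$. Choose the positive integer vector $w$ so that the leading monomial of each $g_i$ has strictly larger weight than its other monomials. Define
$$\|q\|_\lambda=\sum_{\alpha,j}|q_{\alpha,j}|\,\lambda^{w\cdot\alpha+j}.$$
Fix $\lambda\ge2$ so large that, in each $g_i$, the nonleading terms have total norm at most half that of the leading term.

Cancelling the leading term of $q\in\mathcal N$ by subtracting $ax^\alpha g_i$ then lowers $\|q\|_\lambda$ by at least $|a|/2$. The division therefore terminates and gives
$$q=\sum_ih_ig_i,\qquad\sum_i\|h_i\|_1\le2\|q\|_\lambda .$$
After a translation, the element $q$ of the lemma is supported in $[0,\ell]^d$, so $\|q\|_\lambda\le\lambda^{\|w\|_1\ell+t}\|q\|_1$. Write $g_i=Cm_i$. Then $m=\sum_ih_im_i$ satisfies the required bound. ∎
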